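\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cond}[Thm]{Condition}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbK}{\mathbb{K}}
\newcommand{\mbL}{\mathbb{L}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcQ}{\mathcal{Q}}

\title[Irrationality of singular Fano threefold WCIs]{Irrationality of singular Fano threefold weighted complete intersections}
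\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E08, 14J45, 14N35}
\keywords{Fano variety; Rationality questions; Quantum connection}

\begin{document}

\begin{abstract}
We prove that a Fano threefold weighted complete intersection $X$ whose index is smaller than its largest degree is irrational, provided that it has an embedded resolution satisfying three numerical conditions. The singularities need not be quotient singularities, and $X$ need not be birationally solid. Unless the largest degree is twice the index, $X \times \mbP^1$ is irrational as well. As a consequence, every quasismooth member of the $85$ families of codimension $2$ and index $1$ is irrational.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over $\mbC$. This paper concerns the rationality of Fano $3$-folds that are well-formed complete intersections in weighted projective spaces, or WCIs. The \textit{index} of such a variety $X$ is the integer $\iota$ with $\mcO_X(-K_X) \cong \mcO_X(\iota)$. A quasismooth Fano $3$-fold WCI is always assumed to be terminal and not an intersection with a linear cone.

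The quasismooth members of the $95$ families of hypersurfaces of index $1$ are birationally rigid, hence irrational \cite{IM, CPR, CP}. In codimension $2$ there are $85$ families of index $1$ and $40$ of higher index. Of the former, $19$ are birationally rigid, $6$ are birational to del Pezzo fibrations, and the other $60$ are expected to be birationally solid \cite{OkI, AZ, Ok26}. None of the latter is birationally rigid \cite{DG}, and Okada \cite{Ok25} found the first solid family among them, namely $X_{12,14} \subset \mbP(1,2,3,4,7,11)$. His proof classifies the Sarkisov links from $X$ and from a second model with a $cE_6$ point. Such an analysis has to be repeated for each family and each new singularity.

Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} introduced an obstruction of a different kind, based on Iritani's blowup formula for quantum cohomology \cite{Iri}. It has been applied to smooth Fano $3$-folds and $4$-folds \cite{Cai, CCKKM, CHL}, and to conic bundles, including nodal quartic double solids \cite{CKPZ}. Katzarkov and Kontsevich asked whether a smooth Fano WCI is irrational when its index $\iota$ is smaller than its largest degree $d$ (see \cite[\S 1]{CHL}). Almost all Fano $3$-fold WCIs are singular, and then the inequality $\iota < d$ is not enough: a nodal cubic and a quasismooth $X_4 \subset \mbP(1,1,1,2,2)$ are rational. Moreover, the obstruction is defined on a resolution, whose quantum cohomology is in general unknown. Our aim is a criterion for singular WCIs that avoids computing it.

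Let $V \subset \mbP(a_0, \dots, a_{c+4})$ be a well-formed $4$-fold complete intersection of degrees $d_1, \dots, d_c$, where $c \ge 0$, and set $e := \sum a_i - \sum d_i$. Let $X = (F = 0) \subset V$ be a prime divisor of degree $d$, and set $\iota := e - d$. We assume that
\begin{equation} \label{eq:setup}
V \text{ is terminal}, \qquad d \ge d_1, \dots, d_c, \qquad 0 < \iota < d.
\end{equation}

\begin{Cond} \label{cond}
There is a projective resolution $\pi \colon P \to V$, carrying a $\pi$-ample exceptional divisor, such that the proper transform $Y$ of $X$ is smooth and the following hold.
\begin{enumerate}
\item The divisor $Y$ is nef.
\item The space $H^2(Y, \mbQ)$ is spanned by the restrictions of $\pi^*\mcO_V(1)$ and of the $\pi$-exceptional divisors.
\item The discrepancy of each $\pi$-exceptional prime divisor $E$ satisfies $a_V(E) \ge \frac{e}{d} \ord_E(X)$.
\end{enumerate}
\end{Cond}

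\begin{Thm} \label{mainthm}
Assume \eqref{eq:setup} and \emph{Condition~\ref{cond}}. Let $X'$ be a smooth projective $3$-fold which is deformation equivalent to a smooth projective model of $X$. Then $X'$ is irrational. If $d \ne 2\iota$, then $X' \times \mbP^1$ is irrational.
\end{Thm}

The two rational examples above show that (2) and (3) cannot be dropped. For a cubic with one node, the blowup of the node satisfies (1) and (2). For $X_4 \subset \mbP(1,1,1,2,2)$, the blowup of the singular line satisfies (1) and (3).

The resolution can often be built from an anticanonical divisor. Let $\mathsf{p}$ be an isolated singular point of $X$ at which $V$ is smooth. We say that $\mathsf{p}$ has \textit{depth at most $k$} if it is resolved by blowups of $V$ along smooth centers over $\mathsf{p}$ such that $\ord_E(X) \le k \ord_E(\mathfrak{m}_{\mathsf{p}})$ for each exceptional divisor $E$, and the restrictions of these $E$ span, over $\mbQ$, the exceptional divisors of the resolution of $X$. Every such point has finite depth: take an embedded resolution and then blow up each exceptional divisor of the proper transform. An $A_n$ point has depth at most $2\lceil n/2 \rceil$.

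\begin{Thm} \label{thm:elephant}
Assume \eqref{eq:setup}, that $\iota$ divides $d$, and that $X$ is normal with class group of rank $1$. Suppose that $X$ is quasismooth and terminal outside finitely many smooth points $\mathsf{p}_j$ of $V$, which have depth at most $k_j \le d/\iota$. Suppose also that there are
\begin{enumerate}
\item a form $\xi$ of degree $\iota$ such that $S := (\xi = 0) \cap X$ contains $\operatorname{Sing} X$ and $(X, S)$ is plt, and
\item a form $G$ of degree $d$ which vanishes on $\operatorname{Sing} X$, vanishes to order at least $k_j$ at $\mathsf{p}_j$, and does not vanish identically on $S$.
\end{enumerate}
Then $X$ satisfies \emph{Condition~\ref{cond}}.
\end{Thm}

\begin{Cor} \label{cor}
\begin{enumerate}
\item Every quasismooth Fano $3$-fold WCI of codimension $2$ and index $1$ is irrational.
\item The product $X \times \mbP^1$ is irrational for every quasismooth member $X$ of the $95$ families of hypersurfaces of index $1$, of the $66$ non-rigid families of codimension $2$ and index $1$, and of the families $X_{2,3} \subset \mbP^5$ and $X_{12,14} \subset \mbP(1,2,3,4,7,11)$.
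\end{enumerate}
\end{Cor}

These results do not settle the solidity conjectures. We have not checked the hypotheses of Theorem~\ref{thm:elephant} for the other families of higher index. We also do not know whether (1) of Condition~\ref{cond}, which in practice limits the number of singular points, can be removed.

The proof shows that the quantum connection of $Y$ has the exponent $\iota/d - 3/2$. In \S\ref{sec:prelim} we turn an assumption on the exponents into one relation in the quantum $D$-module of $P$. We test this relation on the quantum period of $P$, truncated at a large prime $p$. Only invariants of nearly maximal descendant order matter, and in \S\ref{sec:curves} we show that they are $p$-integral and compute the extremal one. Theorem~\ref{mainthm} follows in \S\ref{sec:proof}, and the applications in \S\ref{sec:appl}. The truncation imitates Igusa's description of the Hasse invariant \cite{Igu}. Reduction modulo $p$ has been applied to quantum connections in \cite{Chen, PS}. For smooth complete intersections, the number $3 - 2\iota/d$ is the Serre dimension computed by Kuznetsov and Perry \cite{KP}.

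\section{Preliminaries} \label{sec:prelim}

\subsection{Exponents of the quantum connection}

Let $W$ be a smooth projective variety of dimension $n$. We write $H(W)$ for its even rational cohomology, and $\deg$ for the operator acting on $H^{2i}$ by $i$. The big quantum product $\star$ is defined over $\Lambda_W[[\tau]]$, where $\Lambda_W$ is the Novikov ring and $\tau = \sum \tau^a \phi_a$ is the general element of $H(W)$, with $\phi_0 = 1$. Let $\mathsf{E} = c_1(W) + \sum (1 - \deg \phi_a) \tau^a \phi_a$ be the Euler element, and set
\[
D := z \partial_z - z^{-1} \mathsf{E} \star {} + \deg - \tfrac{n}{2}.
\]
Let $\mbK$ be an algebraically closed field containing $\Lambda_W[[\tau]]$. Then $H(W) \otimes \mbK[[z]]$ is a direct sum of $zD$-stable \textit{blocks} $\mcH_u$, which lift the generalized eigenspaces of $\mathsf{E} \star$ (see \cite[\S 2]{CHL}). On the block with eigenvalue $u$ we use the operator $D_u := D + u/z$.

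\begin{Def}
Let $R \subset \mbQ$ be a subset with $R + 1 \subset R$. A block is \textit{$R$-regular} if $b(D_u) \mcH_u \subset z \mcH_u$ for some nonzero $b \in \mbQ[t]$ all of whose roots lie in $R$. We say that $W$ is $R$-regular if all its blocks are.
\end{Def}

If $b$ has this property, then $\prod_{j < k} b(D_u - j)$ maps $\mcH_u$ into $z^k \mcH_u$. It follows that a direct sum is $R$-regular if and only if its summands are. We set
\[
R_1 := \{ -\tfrac12, 0, \tfrac12, 1, \dots \}, \qquad R_2 := \tfrac12 \mbZ.
\]
The next statement is a form of the obstruction used in \cite{KKPY, Cai, CCKKM, CHL}.

\begin{Prop} \label{prop:obstruction}
For $i = 1, 2$, being $R_i$-regular is a birational invariant and a deformation invariant of smooth projective $3$-folds $W$. If $W$ is rational, then it is $R_1$-regular. If $W \times \mbP^1$ is rational, then $W$ is $R_2$-regular.
\end{Prop}

\begin{proof}
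We use two decomposition theorems. Each holds after an extension of coefficients and an invertible formal change of the variables $\tau$, and each is an isomorphism of free $\mbK[[z]]$-modules commuting with $D$. The quantum connection of the blowup of $W$ along a smooth center $Z$ of codimension $r$ is the sum of that of $W$ and $r-1$ copies of that of $Z$ \cite[Theorem~1.1]{Iri}. The quantum connection of the projectivization of a rank $r$ bundle on $W$ is the sum of $r$ copies of that of $W$ \cite{IK}.

Suppose that $K_Z$ is nef and $\dim Z = m$. By the dimension axiom, $(\mathsf{E} - \tau^0) \star$ strictly raises degrees, so there is one block, with $u = \tau^0$. The lattice $\bigoplus_i z^{-i} H^{2i}(Z) \otimes \mbK[[z]]$ is stable under $D_u$, and $D_u + m/2$ is nilpotent on it modulo $z$. Hence $Z$ is $(-m/2 + \mbZ_{\ge 0})$-regular. By the two theorems, projective spaces and curves are $R_1$-regular, and all surfaces are $R_2$-regular. The birational assertions now follow from weak factorization \cite{AKMW}. Deformation invariance follows from that of Gromov--Witten invariants.
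\end{proof}

\subsection{Specializing the parameter} \label{sec:special}

From here to the end of \S\ref{sec:proof} we assume \eqref{eq:setup} and Condition~\ref{cond}. Let $A$ be the pullback of the $\mbQ$-Cartier class $\mcO_V(1)$, let $E_i$ be the $\pi$-exceptional prime divisors, and let $L$ be the class of $Y$. We have
\begin{equation} \label{eq:classes}
L = dA - \sum m_i E_i, \qquad K_P = -eA + \sum \alpha_i E_i = -\frac{e}{d} L + \sum b_i E_i,
\end{equation}
where $\alpha_i > 0$ and $b_i = \alpha_i - e m_i/d \ge 0$.

Let $N \subset H^2(P, \mbQ)$ be the span of $A$ and the $E_i$, and let $\Gamma$ be the image of $H_2(P, \mbZ)$ in $N^\vee$. We record curve classes by their images in $\Gamma$. By (2) of Condition~\ref{cond}, the map $H_2(Y, \mbQ) \to N^\vee$ is injective. By the hard Lefschetz theorem, $H(Y)$ is generated as a ring by the image of $N$. Thus $H(P) \to H(Y)$ is surjective, and by Poincar\'e duality its kernel is $\ker(L \cup)$.

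We fix an ample real class $\omega = A - \sum \varepsilon_i E_i$ which is injective on $\Gamma$. If $b_i = 0$, then $m_i > 0$, and we take the $\varepsilon_i$ so small that $\varepsilon_i \le m_i/d$ for these $i$. Let $\Bbbk$ be the field of series $\sum_{\gamma \in \Gamma} c_\gamma q^\gamma$, $c_\gamma \in \mbQ$, having finitely many terms with $\omega \cdot \gamma \le C$ for each $C$. Let $\Lambda$ be the completed monoid ring of the effective classes in $\Gamma$. Since $L$ is nef, there are embeddings
\[
\Lambda \to \Bbbk[[x]], \quad Q^\beta \mapsto q^\beta x^{L \cdot \beta}, \qquad
\Lambda \to \Bbbk[[y]], \quad Q^\beta \mapsto q^\beta y^{L \cdot \beta}.
\]
We use the first for $P$ and the second for $Y$. From now on $\mbK$ is an algebraic closure of $\Bbbk((y))$.

\begin{Lem} \label{lem:special}
Suppose that $Y$ is $R$-regular, and let $\tau^* \in H(Y) \otimes \Lambda$ have no constant term. Then the block $\mcH_0 \subset H(Y) \otimes \mbK[[z]]$ with eigenvalue $0$ at $\tau = \tau^*$ is $R$-regular.
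\end{Lem}

\begin{proof}
We may assume $\mcH_0 \ne 0$. Put $\tau = \tau^* + \sum t^a \phi_a$. This embeds $\Lambda_Y[[\tau]]$ in $O := \mbK[[t]]$. Let $\mcA$ be the quantum algebra $H(Y) \otimes O$. We show that the eigenvalue $0$ does not split over $O$.

Consider the commuting derivations $\partial_{t^a}$ and $\partial_\nu$ of $O$, where $\nu$ runs through a basis of $N$ and $\partial_\nu q^\gamma = (\nu \cdot \gamma) q^\gamma$. For each such derivation $v$, the quantum connection is $\nabla_v = v + z^{-1} C_v \star$, with $C_v = \phi_a$ or $C_v = \nu|_Y + \partial_\nu \tau^*$. The latter classes generate $\mcA$, because their constant terms generate the ring $H(Y)$.

Flatness gives $v(\mathsf{E} \star) = C_v \star {} + [C_v \star, \deg]$. Take the trace against the projector onto a local factor of $\mcA/(t)$ on which $\mathsf{E}$ has eigenvalue $u$. We find that $C_{\partial_\nu}$ has eigenvalue $\partial_\nu u$ on this factor. Hence only one local factor has $u = 0$. Let $\mcA_0$ be the factor of $\mcA$ lifting it.

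Let $J$ be the kernel of the surjection $O[p_v] \to \mcA$ with $p_v \mapsto C_v$. It is closed under the Poisson bracket determined by $\{p_v, f\} = v(f)$ (compare \cite{HMT}). Indeed, the $z$-adically completed algebra generated by $O[z]$ and the symbols $zv$ maps onto $H(Y) \otimes O[[z]]$ by acting on $1$. The kernel $\hat{J}$ reduces to $J$ modulo $z$, and $[\hat{J}, \hat{J}] \subset z \hat{J}$, since the target has no $z$-torsion.

For each $a$, the ideal $J$ contains an element $p_{\partial_{t^a}} - f_a$, where $f_a$ is a polynomial over $O$ in the $p_{\partial_\nu}$. The bracket with this element induces a derivation $\eta_a$ of $\mcA$, hence of $\mcA_0$, with $\eta_a(t^b) = \delta_{ab}$. By Zariski's lemma \cite[Lemma~4]{Zar}, a complete local $\mbQ$-algebra $\mathcal{B}$ with a derivation sending a non-unit $t$ to $1$ is isomorphic to $(\mathcal{B}/t)[[t]]$. Applying this to the $t^a$ in turn, we see that the maximal ideal of $\mcA_0$ is generated by the $t^a$ and nilpotent elements. So $O \to (\mcA_0)_{\mathrm{red}}$ is surjective, and $\mathsf{E}$ has a single eigenvalue $u(t) \in O$ on $\mcA_0$, with $u(0) = 0$.

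The eigenvalues on $\mcA_0$ and on its complement are distinct modulo $t$, so the corresponding splitting of the connection is defined over $O[[z]]$. The summand given by $\mcA_0$ becomes a block of $Y$ over an algebraic closure of $\operatorname{Frac} O$. The condition $b(D_u)\mcH_u \subset z\mcH_u$ says that certain matrix coefficients vanish, and these lie in $O$. We may therefore set $t = 0$.
\end{proof}

Related persistence statements are proved in \cite{Cai, CCKKM, CHL} using powers of the Euler field.

\subsection{A relation in the quantum $D$-module of $P$}

We set $T_P := H(P) \otimes \Bbbk[[z, x]]$, with the small quantum product, and define
\[
\theta := z x \partial_x + L \star, \qquad \delta := z^2 \partial_z - c_1(P) \star {} + z \deg {} + \theta.
\]
By the divisor axiom, $\theta \equiv L \cup$ modulo $x$. Given $\tau^*$ as in Lemma~\ref{lem:special}, we set $T_Y := H(Y) \otimes \Bbbk[[z, y]]$, with the quantum product at $\tau^*$, and define on it
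\[
\theta := z y \partial_y + (L + y \partial_y \tau^*) \star, \qquad \delta := z (D + \tfrac32).
\]
The fundamental solution of $P$ is
\[
S_P(\phi) = \phi + \sum_{\beta \ne 0} \sum_{k \ge 0} \sum_a Q^\beta z^{-k-1} \langle \phi^a \psi^k, \phi \rangle_{0,2,\beta} \, \phi_a,
\]
where $\{\phi^a\}$ is the dual basis. It carries $\theta$ to $z x \partial_x + L$, and $\delta - \theta$ to $z^2 \partial_z - c_1(P) + z \deg$. Likewise, the fundamental solution $S_Y$ of $Y$ at $\tau^*$ carries $\theta$ to $z y \partial_y + L$, and $\delta$ to $z^2 \partial_z - c_1(Y) + z \deg$.

\begin{Lem} \label{lem:Phi}
For a suitable $\tau^*$ there is a $\Bbbk[[z]]$-linear map $\Phi \colon T_P \to T_Y$ with the following properties.
\begin{enumerate}
\item $\Phi$ commutes with $\theta$ and $\delta$, and $\Phi(xm) = \theta(y \Phi(m))$.
\item The induced map $T_P/xT_P \to T_Y/yT_Y$ is surjective with kernel $\ker(L \cup)$.
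\item If $\theta m \in x T_P$, then $\Phi(m) = y \Phi(x^{-1} \theta m)$.
\end{enumerate}
\end{Lem}

\begin{proof}
For a cohomology-valued series put
\[
I \Bigl( \sum_j x^j c_j \Bigr) := \sum_j y^j (L + z)(L + 2z) \cdots (L + jz) \, c_j|_Y.
\]
Since $L$ is nef, the quantum Lefschetz theorem \cite{CG, KKP, Coa} says that $I$ sends the big $J$-function of $P$ to a family of points on the Givental cone of $Y$. Differentiate this family at the origin of $H(P)$. The tangent space of the cone there is the image under $S_Y$, for some $\tau^*$ without constant term, of the series whose Novikov coefficients are polynomial in $z$. Hence $\Phi(\phi) := S_Y^{-1} I S_P(\phi)$ lies in $T_Y$ for $\phi \in H(P)$. We extend it $\Bbbk[[z]]$-linearly and put $\Phi(\sum x^j m_j) := \sum (\theta y)^j \Phi(m_j)$.

We have $I \circ x = (z y \partial_y + L) \circ y \circ I$. Since $c_1(Y) = c_1(P) - L$, the map $I$ also intertwines the images of $\theta$ and $\delta$ under $S_P$ with their images under $S_Y$. This gives (1) on $H(P)$. It extends to $T_P$ because $x$ and $\theta y$ satisfy the same commutation relations with $\theta$ and $\delta$.

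Let $\phi \in \ker(L \cup)$ and write $S_P(\phi) = \sum x^j c_j$. Then $S_P(\theta \phi) = \sum x^j (L + jz) c_j$ is divisible by $x$. So $L c_0 = 0$, that is, $c_0|_Y = 0$, and therefore $I S_P(\phi) = y I (x^{-1} S_P(\theta \phi))$. This proves (3) for $m = \phi$. For $m \in x T_P$, assertion (3) follows from (1), and these two cases suffice.

Finally, the map in (2) kills $\ker(L \cup)$, and its constant term in the Novikov variables is the restriction $H(P) \to H(Y)$. This proves (2).
\end{proof}

By a \textit{monomial} of $T_P$ we mean an element $z^i x^l \phi$ with $\phi \in H(P)$. When $\theta m \in x T_P$, we put $\mathsf{n}(m) := m - y x^{-1} \theta m \in T_P[y]$. If $b \in \mbQ[t]$ has degree $g$, then $\mathsf{B} := z^g b(z^{-1} \delta)$ is a polynomial in $z$ and $\delta$, because $\delta z = z(\delta + z)$.

\begin{Lem} \label{lem:relation}
Suppose that $Y$ is $R$-regular. Then there is a nonzero $b \in \mbQ[t]$ with roots in $R + 3/2$ such that, with $h := \deg b + 1$, an identity
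\begin{equation} \label{eq:relation}
r \, \mathsf{B}(1) = \sum_i r_i \, \delta^h(m_i) + \sum_i r'_i \, \mathsf{n}(m'_i) + m_\infty
\end{equation}
holds in $T_P[y]$. Here the sums are finite, $r, r_i, r'_i \in \Bbbk[y]$ with $r \ne 0$, the $m_i$ and $m'_i$ are monomials, and $m_\infty \in (z^h, x^h) T_P[y]$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:special} we can choose $b$ with $\mathsf{B} \mcH_0 \subset z^h \mcH_0$. On the other blocks $\delta$ is bijective modulo $z^h$. Hence, over $\mbK$ and modulo $z^h$, the element $\Phi(\mathsf{B}(1))$ lies in the image of $\delta^h$. By (1) and (2) of Lemma~\ref{lem:Phi}, this image is spanned by the $\Phi(\delta^h(m))$ with $m$ a monomial.

Let $M'$ be the quotient of $(T_P/z^h)[y]$ by the $\Bbbk[y]$-span of the elements $\mathsf{n}(m)$. By Lemma~\ref{lem:Phi}, $\Phi$ induces a map $M' \to T_Y/z^h$. It is an isomorphism modulo $y$, since $M'/y$ is the quotient of $T_P$ by $z^h T_P$, $x T_P$ and $\ker(L \cup)$. The target is free over $\Bbbk[[y]]$, so the map is an isomorphism modulo every power of $y$.

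Let $M''$ be the quotient of $M'$ by the span of $x^h T_P$. It is a finite $\Bbbk[y]$-module, and by the above $M'' \otimes \Bbbk[[y]]$ is a quotient of $T_Y/z^h$. So $\mathsf{B}(1)$ is in the span of the $\delta^h(m)$ in $M'' \otimes \mbK$, hence in $M'' \otimes \Bbbk(y)$. Clearing denominators gives \eqref{eq:relation}.
\end{proof}

\section{Curves through a general point} \label{sec:curves}

Let $U \subset P$ be the open set on which $\pi$ is an isomorphism and the nonzero homogeneous coordinates have coprime weights. Its complement is the union of the $E_i$ and a set $Z_0$ of codimension at least $2$. We fix a very general point $\mathsf{o} \in U$. By \cite[II.3.7 and II.3.11]{Kol}, the non-free rational curves of any given degree lie in a closed set not containing $\mathsf{o}$, and in each component of the space of rational curves through $\mathsf{o}$ the general member avoids $Z_0$. By \eqref{eq:classes}, a free rational curve $C$ satisfies $2 \le -K_P \cdot C \le \frac{e}{d} L \cdot C$. As $e < 2d$, we get
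\begin{equation} \label{eq:free}
L \cdot C \ge 2.
\end{equation}

For $\beta \ne 0$ and $s \in \{1, 2\}$, let $M_s(\beta) \subset \overline{M}_{0,s}(P, \beta)$ be the stack of stable maps $f \colon C \to P$ sending the first marking $\mathsf{x}_1$ to $\mathsf{o}$. Invariants with a point class at $\mathsf{x}_1$ are integrals over its virtual class. Let $\mbL$ be the cotangent line at $\mathsf{x}_1$, so that $\psi = c_1(\mbL)$, and let $C_1$ be the component containing $\mathsf{x}_1$. We call the connected components of $\overline{C \setminus C_1}$ the \textit{trees} of $f$.

Choose a common multiple $n_0$ of the weights such that a basis $s_0, s_1, \dots$ of the forms of degree $n_0$ embeds $V$, with $s_0(\mathsf{o}) \ne 0$. Let $t$ be a coordinate on $C_1$ with its pole at $\mathsf{x}_1$, extended to be constant on each tree. Givental's morphism from stable maps to quasimaps \cite{Giv} assigns to $f$ polynomials $s_i(t)$ of formal degree $n_0 A \cdot \beta$ and leading coefficients $s_i(\mathsf{o})$. Their ratios define $\pi \circ f|_{C_1}$, and their common zeros record the positions and the $A$-degrees of the trees.

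We translate $t$ so that the second coefficient of $s_0(t)$ vanishes. Then the $j$th coefficient after the leading one of each $s_i(t)$ is a section of $\mbL^j$. For $s = 2$ we add the section $t(\mathsf{x}_2)$ of $\mbL$. We call all of these the \textit{coefficient sections}.

\begin{Lem} \label{lem:bpf}
Let $p$ be a prime with $L \cdot \beta < 2p$. Then the coefficient sections of degree prime to $p$ have no common zero on $M_s(\beta)$.
\end{Lem}

\begin{proof}
At a common zero, the tuple $(s_i(t))$ is invariant up to a scalar under $t \mapsto \zeta t$ with $\zeta^p = 1$, and $t(\mathsf{x}_2) = 0$ if $s = 2$. If $C_1$ is not contracted, then $f|_{C_1}$ is a $p$-fold cover of a rational curve through $\mathsf{o}$. If $C_1$ is contracted, then every tree contains a curve through $\mathsf{o}$. By stability some tree is attached at a point with $t \ne 0$, so there are at least $p$ trees. In both cases \eqref{eq:free} gives $L \cdot \beta \ge 2p$.
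\end{proof}

In particular, the coefficient sections define a morphism $\rho$ from $M_s(\beta)$ to a weighted projective space, and $\psi$ is a pullback by $\rho$.

\begin{Lem} \label{lem:dim}
Let $Z \subset M_s(\beta)$ be an irreducible closed substack. A general member of $Z$ has a set of free components, of total class $\beta'$, such that
\[
\dim \rho(Z) \le -K_P \cdot \beta' + s - 3.
\]
If equality holds, then $C_1$ is not contracted and $\beta' = f_*[C_1]$.
\end{Lem}

\begin{proof}
On a dense open subset of $Z$, the point $\rho(f)$ depends only on $f|_{C_1}$ and the special points of $C_1$.

Suppose that $C_1$ is not contracted. It is free, so $(C_1, \mathsf{x}_1, f|_{C_1})$ depends on at most $-K_P \cdot f_*C_1 - 2$ parameters. With these fixed, let $l$ be the number of trees whose attaching point still moves. Each of these trees passes through a general point of the curve $f(C_1) \ni \mathsf{o}$, so it contains a free component. We select $C_1$ and one free component in each of them. Then $\dim \rho(Z) \le -K_P \cdot f_*C_1 - 2 + l + (s - 1)$, while $-K_P \cdot \beta' \ge -K_P \cdot f_*C_1 + 2l$.

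Suppose that $C_1$ is contracted and carries $l \ge 1$ trees. We select one component through $\mathsf{o}$ in each. Then $\dim \rho(Z) \le l + s - 3$, while $-K_P \cdot \beta' \ge 2l$.
\end{proof}

Let $B > 1$ be a real number and put $\kappa := (B\iota - 1)/d > 0$. By \eqref{eq:classes},
\begin{equation} \label{eq:weightclass}
\omega + B(K_P + L) = -\kappa L + \sum \Bigl( B b_i + \frac{m_i}{d} - \varepsilon_i \Bigr) E_i.
\end{equation}
We take $B$ so large that the coefficients of the $E_i$ are non-negative, and set
\[
w(\beta, k) := \omega \cdot \beta + B (L \cdot \beta - k - 1).
\]

\begin{Prop} \label{prop:window}
Let $\phi \in H(P)$.
\begin{enumerate}
\item If $\langle \pt \, \psi^k, \phi \rangle_{0,2,\beta} \ne 0$, then $w(\beta, k) \ge -\kappa L \cdot \beta$ and $k + 1 \le \frac{e}{d} L \cdot \beta$.
\item For each constant $C'$, the following holds for all large primes $p$. If $L \cdot \beta \le p$ and $w(\beta, k) \le -\kappa p + C'$, then $\langle \pt \, \psi^k, \phi \rangle_{0,2,\beta} \in \mbZ_{(p)}$.
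\end{enumerate}
\end{Prop}

\begin{proof}
Let $Z \subset M_2(\beta)$ be irreducible with $\dim \rho(Z) \ge k$, and let $\beta'$ be as in Lemma~\ref{lem:dim}. Then $k + 1 \le -K_P \cdot \beta'$. The class $\beta - \beta'$ is effective, $L$ is nef, and $E_i \cdot \beta' \ge 0$. Hence $k + 1 \le \frac{e}{d} L \cdot \beta$, and \eqref{eq:weightclass} gives
\begin{equation} \label{eq:bubble}
w(\beta, k) \ge \omega \cdot (\beta - \beta') - \kappa L \cdot \beta.
\end{equation}
If there is no such $Z$, then $\psi^k = 0$. This proves (1).

We prove (2). Let $\Sigma \subset M_2(\beta)$ be the closed substack of maps with an automorphism of order $p$. We claim that $\dim \rho(\Sigma) < k$. Otherwise \eqref{eq:bubble} applies to a component $Z$ of $\Sigma$, so $\omega \cdot (\beta - \beta') \le C'$.

By stability, an automorphism of order $p$ of a general member of $Z$ acts nontrivially on the union of the non-contracted components. So it permutes $p$ of them, or exhibits one of them as a $p$-fold cover. These components are not free, by \eqref{eq:free} and $L \cdot \beta \le p$. They therefore contribute to $\beta - \beta'$, and $\omega \cdot (\beta - \beta')$ is at least $p$ times the least $\omega$-degree of a curve. For large $p$ this is a contradiction, and the claim follows.

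By Lemma~\ref{lem:bpf}, there is an integer $l$ prime to $p$ such that the polynomials of degree $l$ in the coefficient sections have no base point. By the claim, the common zero locus of $k$ general ones is a compact subset of $M_2(\beta) \setminus \Sigma$. Thus $l^k$ times the invariant is the integral of $\phi$ against a localized top Chern class and the virtual class of $M_2(\beta) \setminus \Sigma$.

The virtual class is the intersection of an integral cone with the zero section of a vector bundle \cite{BF}. All stabilizers of $M_2(\beta) \setminus \Sigma$ have order prime to $p$, so this intersection, the Chern class and the degree map are defined with coefficients in $\mbZ_{(p)}$. The class $\phi$ is $p$-integral for large $p$. This proves (2).
\end{proof}

\begin{Prop} \label{prop:top}
Let $n$ be a positive integer, and let $\beta_n \in N^\vee$ be the class with $A \cdot \beta_n = n$ and $E_i \cdot \beta_n = 0$ for all $i$. Then
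\[
f_n := \langle \pt \, \psi^{en-2} \rangle_{0,1,\beta_n} = \frac{\prod_i (d_i n)!}{\prod_i (a_i n)!}.
\]
\end{Prop}

\begin{proof}
Fix homogeneous coordinates $(o_i)$ of $\mathsf{o}$. Consider tuples of polynomials $x_i(t) = o_i t^{a_i n} + \cdots$ such that the second coefficient of $s_0(x(t))$ vanishes. After removing the tuple $(o_i t^{a_i n})$ and dividing by the rescaling of $t$, they form a weighted projective stack. Its weights are $1, \dots, a_i n$ for each $i$, with a single weight $1$ omitted.

Substituting $x(t)$ into the equation of degree $d_i$ of $V$ gives equations of degrees $1, \dots, d_i n$. Together they define a closed substack $\mcQ$ with a virtual class of dimension $en - 2$, on which $c_1(\mcO(1))^{en-2}$ has degree $\prod (d_i n)! / \prod (a_i n)!$. The coefficients of the $s_i(x(t))$ have no common zero on $\mcQ$, and we again write $\rho$ for the morphism they define.

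Let $M^\circ$ be the stack of maps $\mbP^1 \to U$ of degree $n$ sending the marking to $\mathsf{o}$. It is open in both $M_1(\beta_n)$ and $\mcQ$, and it is smooth of dimension $en - 2$. On it the line bundles $\mbL$ and $\mcO(1)$, and the two maps $\rho$, agree. It is enough to show that the image under $\rho$ of each of the two complements has dimension less than $en - 2$. Indeed, the zeros of $en - 2$ general polynomials in the coefficient sections then lie in $M^\circ$, and they compute both degrees.

For $M_1(\beta_n)$ we apply Lemma~\ref{lem:dim}. We have
\[
-K_P \cdot \beta' = e A \cdot \beta' - \sum \alpha_i E_i \cdot \beta' \le en.
\]
If $\dim \rho(Z) \ge en - 2$, then all the inequalities are equalities. As $\alpha_i > 0$, the curve $f|_{C_1}$ has $A$-degree $n$, misses the $E_i$, and is general in its family. So it lies in $U$. A tree attached to it would have positive $A$-degree, so there is none, and $Z$ meets $M^\circ$.

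A point of $\mcQ$ determines a map $g \colon \mbP^1 \to P$ through $\mathsf{o}$ and the lengths $\min_i \ord_{t_0}(x_i)/a_i$ at the points $t_0$, and it is determined by them. The lengths add up to $n - A \cdot g_*[\mbP^1]$, and they are integers on $g^{-1}(U)$. The points with $g$ constant form a family of dimension at most $n - 2$.

Suppose that $g$ is not constant, and that $l$ points of $g^{-1}(U)$ have positive length. Such points of $\mcQ$ form a family of dimension at most $-K_P \cdot g_*[\mbP^1] - 2 + l$. Since $e > 1$ and $\alpha_i > 0$, this is less than $en - 2$ unless all lengths vanish and $g$ misses the $E_i$. In that case a general member of the family lies in $M^\circ$.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}} \label{sec:proof}

\begin{Prop} \label{prop:exponent}
If $Y$ is $R$-regular, then $\iota/d - 3/2 \in R$.
\end{Prop}

\begin{proof}
Fix the identity \eqref{eq:relation} and let $g = \deg b$. We show that $b(\iota/d) = 0$.

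Multiplying by a power of $q$, we may assume that $r$ is the sum of a nonzero $r_0 \in \mbQ[y]$ and of terms $q^\gamma$ with $\omega \cdot \gamma > 0$. The operators $\theta$ and $\delta$ involve only effective classes. So there is a constant $C_0$ such that $\omega \cdot \gamma \ge -C_0$ for every $q^\gamma$ occurring in $r_i$, $r'_i$ or $m_\infty$. We enlarge the number $B$ of \S\ref{sec:curves} so that $B > C_0$, and give $q^\gamma y^j z^i$ the \textit{weight} $\omega \cdot \gamma + Bi$. All these choices are made before the prime $p$.

Write $\sum_j F_j(m) x^j$ for the component in $H^0(P)$ of $S_P(m)$, where $S_P$ is extended linearly in $q$, $x$ and $z$. For $\phi \in H(P)$, the coefficients of $F_j(\phi)$ are the invariants $\langle \pt \, \psi^k, \phi \rangle_{0,2,\beta}$ with $L \cdot \beta = j$, apart from the classical term. We have
\[
F_j(xm) = F_{j-1}(m), \quad F_j(\theta m) = jz F_j(m), \quad F_j(\delta m) = (z^2 \partial_z + jz) F_j(m).
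\]
By (1) of Proposition~\ref{prop:window}, $F_j(\phi) \in \Bbbk[z^{-1}]$, the term $F_0(\phi)$ is the component of $\phi$ in $H^0(P)$, and
\begin{equation} \label{eq:bound}
\text{every term of $z^j F_j(z^i x^l \phi)$ has weight at least $B(i + l) - \kappa j$.}
\end{equation}

Let $p = dn + 1$ be a large prime. We define a $\Bbbk[y]$-linear map by
\[
\Psi(m) := \sum_{j=0}^{p-1} j! \, y^j z^j F_j(m).
\]
Then $\Psi(\delta m) = z^2 \partial_z \Psi(m)$. If $\theta m \in x T_P$, then $F_0(m) = 0$, because $L \ne 0$, and $F_{j-1}(x^{-1} \theta m) = jz F_j(m)$. So all terms but one cancel in
\[
\Psi(\mathsf{n}(m)) = -p! \, y^p z^p F_p(m).
\]
Applying $\Psi$ to \eqref{eq:relation}, we obtain
\begin{equation} \label{eq:final}
\begin{split}
r z^g \, b(z \partial_z) \Psi(1) = {} & \sum_i r_i (z^2 \partial_z)^h \Psi(m_i) + \Psi(m_\infty) \\
& - p! \, y^p \sum_i r'_i \, z^p F_p(m'_i).
\end{split}
\end{equation}
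We compare the coefficients of $q^{\beta_n} z^{g - \iota n}$, which are polynomials in $y$. Note that $L \cdot \beta_n = p - 1$, and that this monomial has weight $w_* := Bg - \kappa(p-1)$.

By the string equation, $q^{\beta_n} z^{-en}$ has coefficient $f_n$ in $F_{p-1}(1)$. By \eqref{eq:bound}, only the part $r_0$ of $r$ contributes. So the coefficient on the left of \eqref{eq:final} is
\[
r_0(y) \, y^{p-1} \, b(-\iota n) \, (p-1)! \, f_n.
\]

By \eqref{eq:bound} again, every term in the first line on the right has weight at least $Bh - \kappa(p-1) - C_0 > w_*$. These terms do not contribute.

In the last sum, the terms of $z^p F_p(m'_i)$ have weight at least $-\kappa p$. Hence only the terms of $r'_i$ of weight at most $Bg + \kappa$ can contribute. They are finite in number and independent of $p$, so their coefficients are $p$-integral for large $p$. They are multiplied by invariants $\langle \pt \, \psi^k, \phi \rangle_{0,2,\beta}$ with $\phi$ in a fixed finite set, $L \cdot \beta \le p$, and
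\[
w(\beta, k) \le w_* + C_0 = -\kappa p + (Bg + \kappa + C_0).
\]
By (2) of Proposition~\ref{prop:window}, these invariants are $p$-integral. Because of the factor $p!$, the coefficient on the right lies in $p \mbZ_{(p)}[y]$.

Since $d_i n \le dn < p$, Proposition~\ref{prop:top} shows that the numerator of $f_n$ is prime to $p$. For large $p$ the polynomial $r_0$ is nonzero modulo $p$. Hence $b(-\iota n) \equiv 0$ modulo $p$. As $dn \equiv -1$, this says $b(\iota/d) \equiv 0$ modulo $p$. There are infinitely many primes $p \equiv 1$ modulo $d$, so $b(\iota/d) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We have $-3/2 < \iota/d - 3/2 < -1/2$. So $Y$ is not $R_1$-regular by Proposition~\ref{prop:exponent}, and it is not $R_2$-regular unless $d = 2\iota$. Proposition~\ref{prop:obstruction} gives both assertions.
\end{proof}

\section{Proofs of Theorem~\ref{thm:elephant} and Corollary~\ref{cor}} \label{sec:appl}

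\subsection{Construction of the resolution}

For a form $\xi$ of degree $\iota$ we put $S_V := (\xi = 0) \subset V$ and $S := S_V \cap X$. The first lemma does not require $V$ to be terminal.

\begin{Lem} \label{lem:discrep}
Suppose that $V$ is smooth in codimension $2$ and $(X, S)$ is plt. Let $E$ be an exceptional divisor over $V$ whose center is contained in $X$ and is different from $S$. Then $a_V(E) \ge \ord_E(X) + \ord_E(S_V)$.
\end{Lem}

\begin{proof}
The surface $S$ is connected and normal, hence irreducible. Choose an effective Cartier divisor $\Delta$ on $V$ containing the center of $E$ but not $S$. For small $\epsilon > 0$, the pair $(X, S + \epsilon \Delta|_X)$ is log canonical. By inversion of adjunction \cite{Kaw}, so is $(V, X + S_V + \epsilon \Delta)$ near $X$. Hence the discrepancy of $E$ for $(V, X + S_V)$ is greater than $-1$. It is an integer, since $K_V + X + S_V \sim 0$.
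\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elephant}]
Let $\mcL$ be the net spanned by $F$, $\xi^{d/\iota}$ and $G$. It has no fixed component on $X$, and every singular point of $X$ is a base point. We perform a sequence of normalized blowups of $V$, keeping the names $X$ and $\mcL$ for the proper transforms. At each stage we maintain two properties.
\begin{enumerate}
\item[(a)] $X$ is a member of $\mcL$, that is, $\ord_E(F) = \ord_E(\mcL)$ for each exceptional divisor $E$.
\item[(b)] The exceptional divisors on $X$ are spanned over $\mbQ$ by restrictions of exceptional divisors over $V$.
\end{enumerate}
By (a), $\mcL$ is free away from $X$, so modifications away from $X$ preserve both properties.

We first resolve the points $\mathsf{p}_j$ as in the definition of depth. The forms $\xi^{d/\iota}$ and $G$ vanish to order at least $k_j$ at $\mathsf{p}_j$, so (a) and (b) hold.

Next, let $\mathsf{p}$ be a point of type $\frac1r(1, a, r-a)$ on $X$. Near $\mathsf{p}$, the ambient $4$-fold is $\mbC^4/\mu_r$ and $X$ is defined by the fourth coordinate. All members of $\mcL$ are semi-invariants with the same character $l \bmod r$ as this coordinate. We choose its representative $l$ with $0 < l \le r$ if $\mathsf{p}$ is a base point, and $l = 0$ otherwise. Then we blow up with weights $\frac1r(1, a, r-a, l)$.

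Every member of $\mcL$ has order at least $l/r$ along the new divisor, so (a) is preserved. On $X$ we obtain the Kawamata blowup, with new points of indices $a$ and $r - a$ and the same local description. Its exceptional divisor is the restriction of the new divisor, so (b) is preserved.

If $l = 0$, the center is the fourth coordinate axis, and we need its closure to meet $X$ only at $\mathsf{p}$. Such a point is not one of the original singular points, as those are base points. So it was created by an earlier step. If that step had $l > 0$, the axis is a coordinate line of the exceptional $\mbP(1, a, r-a, l)$ of that step, and meets $X$ once. If it had $l = 0$, the axis is a section over the earlier center, and we conclude by induction.

After finitely many steps, $X$ is smooth and lies in the smooth locus of the $4$-fold. We resolve the $4$-fold away from $X$. Finally, we remove the base locus of $\mcL|_X$ by blowing up the $4$-fold along smooth irreducible centers contained in this base locus. We first make the base ideal on $X$ that of a simple normal crossing divisor, and then blow up the components of this divisor repeatedly. As $X$ has multiplicity $1$ along each center, (a) and (b) persist.

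Let $\pi \colon P \to V$ be the result and $Y$ the proper transform. The system $\mcL$ is now free and contains $Y$, so $Y$ is nef. The original $X$ is a klt Fano variety with class group of rank $1$. Hence $H^2(Y, \mbQ)$ is spanned by $A$ and the exceptional divisors, and (b) gives (2) of Condition~\ref{cond}.

It remains to check (3). It is clear if the center of $E$ is not contained in $X$. Otherwise the center is not $S$, since $S$ is not in the base locus of $\mcL$. By Lemma~\ref{lem:discrep} and (a),
\[
a_V(E) \ge \ord_E(F) + \ord_E(\xi) \ge \Bigl( 1 + \frac{\iota}{d} \Bigr) \ord_E(F). \qedhere
\]
\end{proof}

\subsection{Quasismooth members}

\begin{Lem} \label{lem:terminal}
Let $X$ be a quasismooth Fano $3$-fold WCI of largest degree $d$, and let $V$ be defined by omitting an equation of degree $d$. Suppose that $\xi$ is a coordinate of weight $\iota$, and that $S$ is quasismooth and contains $\operatorname{Sing} X$. Then $(X, S)$ is plt, and every exceptional divisor over $V$ with center in $X \cup S_V$ has positive discrepancy.
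\end{Lem}

\begin{proof}
The pair $(X, S)$ is locally the quotient of a smooth pair by an action which is free outside a point, so it is plt. Both $V$ and $S_V$ are quasismooth near the ample divisor $X$, hence outside finite sets, and they meet the singular locus of the weighted projective space in dimension at most $1$. So they are normal and well-formed, $V$ is smooth in codimension $2$, and $K_{S_V} \sim \mcO(-d)$.

We claim that $S_V$ is klt. Its non-klt locus is finite. Suppose that it contains a point $\mathsf{p}$, and let $a$ be the weight of a coordinate not vanishing at $\mathsf{p}$. All weights are less than $d$, so $\mcO(-a) - K_{S_V}$ is ample. By Nadel vanishing, the multiplier subsheaf $\mathcal{J} \subset \mcO_{S_V}(-a)$ has $H^1(\mathcal{J}) = 0$. The quotient $\mcO_{S_V}(-a)/\mathcal{J}$ has finite support, and it is nonzero because $\mcO(-a)$ is invertible at $\mathsf{p}$. This contradicts $H^0(\mcO_{S_V}(-a)) = 0$.

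By inversion of adjunction \cite[Theorem~5.50]{KM}, the pair $(V, S_V)$ is plt near $S_V$. The divisor $K_V + S_V$ is Cartier away from $X$. So an exceptional divisor $E$ with center contained in $S_V$ but not in $X$ has $a_V(E) \ge \ord_E(S_V) > 0$. For centers in $X$ other than $S$ we use Lemma~\ref{lem:discrep}, and $V$ is smooth at the generic point of $S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We begin with (2). The quasismooth members of a family have a connected parameter space, over which their singularities are locally trivial. A functorial resolution therefore gives a smooth projective family. By Theorem~\ref{mainthm}, it is enough to check the hypotheses of Theorem~\ref{thm:elephant} for a general member. The class group has rank $1$ by \cite[Theorem~3.2.4]{Dol}, and $d > 2\iota$ in every case.

Suppose that $\iota = 1$. Each family in question has a coordinate $\xi$ of weight $1$, and for a general member $S$ is a quasismooth K3 surface \cite[\S\S 13 and 16]{IF}. It contains $\operatorname{Sing} X$. By Bertini's theorem $V$ is smooth where $\xi \ne 0$, so $V$ is terminal by Lemma~\ref{lem:terminal}.

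For $G$ we take a monomial of degree $d$, not involving $\xi$, whose variables have coprime weights. It vanishes on $\operatorname{Sing} X$ and not identically on $S$. For a hypersurface, take the product of the four coordinates other than $\xi$. For $X_{2,3}$, take the cube of another coordinate. Each of the $66$ non-rigid families has a center of Type I \cite{OkI, AZ}, which means that it has the form
\[
X_{r + b_1, \, r + b_2} \subset \mbP(1, a, r-a, r, b_1, b_2), \qquad \gcd(a, r) = 1, \quad b_1 \le b_2.
\]
Here we take the product of the coordinates of weights $a$, $r-a$ and $b_2$.

Consider $X_{12,14} \subset \mbP(1_x, 2_y, 3_z, 4_t, 7_v, 11_w)$, where $\iota = 2$ and $d = 14$. Its only singular point is the $w$-coordinate point. We take $\xi = y$ and $G = x^{14}$. On $(y = 0)$, a base point of $|\mcO(12)|$ has $x = z = t = 0$, and a base point of $|\mcO(14)|$ has $x = v = wz = zt = 0$. The equations contain $t^3$, $z^4$ and $v^2$, so the only such point on $X$ is the $w$-coordinate point. There the monomials $wx$ and $wz$ make $S$ quasismooth. By Bertini's theorem, $S$ is quasismooth everywhere.

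Where $y \ne 0$, the hypersurface $V$ is quasismooth, and its singularities are three terminal points of type $\frac12(1,1,1,1)$. So $V$ is terminal by Lemma~\ref{lem:terminal}. This proves (2).

Assertion (2) covers $67$ of the $85$ families in (1). Every quasismooth member of the other $18$ is birationally rigid by \cite[Theorem~3.1]{Ok26}, and hence irrational.
\end{proof}

\end{document}
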